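\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\cQ{\mathcal Q}
\def\cB{\overline B}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Parametrizations of the Brownian trace]
{H\"older parametrizations of the planar Brownian trace: the optimal modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
No change of time makes a Brownian path $1/2$-H\"older continuous. We show that the trace of planar Brownian motion is nevertheless, almost surely, the image of a $1/2$-H\"older curve, and we determine by an integral test which moduli of continuity are possible. For instance, the trace is the image of a curve with modulus
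$\sqrt{t(\log\log \frac1t)^{\theta}/\log \frac1t}$ if and only if $\theta>1$.

First, we attach to a plane continuum its splitting numbers, which record where it fails to be connected at a given scale. Next, we show that a continuum with finite packing content and summable splitting numbers can be parametrized with the prescribed modulus. The curve is a limit of Euler tours of doubled spanning trees. Finally, we estimate the splitting numbers of the Brownian trace.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}\label{sec:intro}

By the Hahn--Mazurkiewicz theorem, every locally connected continuum is a continuous image of an interval. The H\"older parametrization problem asks how regular such a map can be. For a set of dimension $s$, no exponent above $1/s$ is possible, and the delicate question is whether $1/s$ itself is attained. In this paper we solve the problem for the trace of planar Brownian motion.

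\subsection{A brief history}
Remes \cite{Remes} proved that a connected self-similar set of dimension $s$ with the open set condition is the image of a $1/s$-H\"older curve. Badger and Vellis \cite{BV} extended his method to other iterated function systems. Badger, Naples and Vellis \cite{BNV} gave a condition, in terms of flatness, for a set to be contained in such a curve. For random curves, Aizenman and Burchard \cite{AB} derived H\"older parametrizations from crossing estimates. None of these results decides the critical exponent for the Brownian trace.

Let $W$ be a Brownian motion in $\R^d$, $d\geq2$. Its \emph{trace} $W[0,1]$ has dimension $2$. L\'evy's modulus of continuity of $W$ is of order $\sqrt{t\log(1/t)}$. Taylor \cite{Taylor} showed that the exact variation function of $W$ is $r^2/\log\log(1/r)$. Thus a change of time improves the modulus to $\sqrt{t\log\log(1/t)}$, and no further. For $d\geq3$, Taylor and Tricot \cite{TT} showed that the same function is the exact packing gauge of the trace. Hence in these dimensions nothing is gained by running through the trace in another order.

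The plane is different. Le Gall and Taylor \cite{LT} proved that, for gauges slightly below $r^2\log(1/r)$, the packing measure of the planar trace is zero or infinite according to an integral test. Packing measure limits the regularity of a parametrization, but it does not produce one. It takes no account of how the set is connected, whereas a parametrization has to stay inside the set. To our knowledge, Taylor's modulus was the best one known for a curve whose image is the planar trace.

\subsection{The main result}

\begin{defi}
A \emph{gauge} is a homeomorphism $\psi$ of $[0,\infty)$ such that $\psi(2r)\leq D\psi(r)$ for some constant $D$. A map $\gamma:[0,1]\to\R^2$ is a \emph{$\psi$-curve} if there is a constant $C$ with
$$
\psi(|\gamma(s)-\gamma(t)|)\leq C|s-t|\quad\text{for all } s,t\in[0,1].
$$
If its image equals $K$, we call it a \emph{$\psi$-parametrization} of $K$.
\end{defi}

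Let $h:[1,\infty)\to(0,\infty)$ be a function such that
\begin{equation}\label{eq:h}
h(x)\ \text{is non-decreasing and }\ h(x)/x\ \text{is non-increasing}.
\end{equation}
Put $h(x)=h(1)$ for $x<1$. Then
$$
\psi_h(r)=r^2\,h(\log(1/r))
$$
is a gauge, with $D=4$. We denote by $\mu$ the \emph{occupation measure}, that is, the image under $W$ of Lebesgue measure on $[0,1]$.

\begin{theorem}\label{thm:main}
Let $W$ be a planar Brownian motion and let $h$ satisfy \eqref{eq:h}.

$(i)$ If $\int_1^\infty h(x)x^{-2}\,dx<\infty$, then almost surely $W[0,1]$ admits a $\psi_h$-parametrization.

$(ii)$ If $\int_1^\infty h(x)x^{-2}\,dx=\infty$, then almost surely the image of every $\psi_h$-curve is $\mu$-null. In particular, no $\psi_h$-curve covers $W[0,1]$.
\end{theorem}

The new assertion is $(i)$. Assertion $(ii)$ comes from the lower density estimate of Le Gall and Taylor \cite{LT}, whose proof we include in the form that we need. Taking $h=1$, and then $h(x)=x/\log^\theta(x+e^\theta)$, we obtain the following.

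\begin{coro}
Almost surely, the planar Brownian trace is the image of a $1/2$-H\"older curve. For $\theta>0$, it is almost surely the image of a curve with modulus of continuity
$$
O\left(\sqrt{\frac{t\,(\log\log (1/t))^{\theta}}{\log (1/t)}}\right),\quad t\to0,
$$
if $\theta>1$, and almost surely it is not if $\theta\leq1$.
\end{coro}

\subsection{Packing content and splitting numbers}
We deduce Theorem \ref{thm:main}$(i)$ from a deterministic criterion. We write $B(x,r)$ and $\cB(x,r)$ for open and closed discs. Let $K\subset\R^2$ be a continuum. Its \emph{packing content} is
$$
P_\psi(K)=\sup\sum_i\psi(\rho_i),
$$
where the supremum is over all finite families of disjoint discs $B(x_i,\rho_i)$ with $x_i\in K$ and $\rho_i\leq1$.

\begin{defi}
The \emph{splitting number} $\kappa(z,r)$ is the number of connected components of $K\cap\cB(z,2r)$ which meet $\cB(z,r)$. Let $Z(r)=\frac r4\Z^2$. The \emph{splitting sum} of $K$ is
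$$
S_\psi(K)=\sum_{i\geq0}\ \sum_{z\in Z(2^{-i})}\psi(2^{-i})\,\bigl(\kappa(z,2^{-i})-1\bigr)_+ .
$$
\end{defi}

\begin{theorem}\label{thm:tour}
Let $K$ be a plane continuum and let $\psi$ be a gauge. If $P_\psi(K)$ and $S_\psi(K)$ are finite, then $K$ admits a $\psi$-parametrization.
\end{theorem}

As in \cite{Remes,BV}, we approximate $K$ by trees and traverse every edge twice. An arbitrary tour of this kind will not do. It may return along a whole branch without visiting anything on the way, and the cost of these returns adds up over the scales. The side trees must therefore be shared between the outward and the return journey, an idea which goes back to Remes. In our setting the side trees have very unequal weights, and we share them by means of a colouring due to Keszegh \cite{Keszegh}.

For the Brownian trace, a disc of radius $r$ is hit with probability of order $1/\log(1/r)$. Once hit, it is usually crossed so often that all the crossings are connected to each other. So it splits only with probability $O(1/\log^2(1/r))$, and this makes the splitting sum converge under the same test as the packing content.

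\medskip

The paper is organized as follows. In Section \ref{sec:cells} we divide a net of $K$ into connected cells. Section \ref{sec:tree} constructs the spanning tree, and Section \ref{sec:tour} constructs the tour. Theorem \ref{thm:tour} is proved in Section \ref{sec:limit}. Section \ref{sec:BM} contains the estimates for Brownian motion, and Theorem \ref{thm:main} is proved in Section \ref{sec:main}.

\section{\textbf{Cells of a continuum}}\label{sec:cells}

In Sections \ref{sec:cells}--\ref{sec:limit}, $K$ and $\psi$ satisfy the assumptions of Theorem \ref{thm:tour}, and we abbreviate $P=P_\psi(K)$, $S=S_\psi(K)$. Set
$$
A=21\cdot626,\qquad L=2^{20},\qquad r_j=L^{-j}.
$$
Note that $L\geq10A$.

\subsection{The approximating graph}
Fix a large integer $n$ and put $\varepsilon=r_n/100$. Let $V\subset K$ be a finite set such that every point of $K$ is within distance $\varepsilon$ of $V$. Let $G$ be the graph on $V$ in which two distinct points are adjacent if their distance is at most $3\varepsilon$. All distances and diameters below are Euclidean.

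\begin{lemma}\label{lem:chain}
If $x,y\in V$ lie in a connected set $E\subset K$, then they are joined by a path of $G$ whose vertices are within distance $\varepsilon$ of $E$. In particular, $G$ is connected.
\end{lemma}

\begin{proof}
Join $x$ to $y$ by a finite sequence in $E$ with steps at most $\varepsilon$. Replace each intermediate point by a nearest point of $V$.
\end{proof}

\subsection{Construction of the cells}
We construct partitions $\cQ_{n+1},\cQ_n,\dots,\cQ_1$ of $V$, each coarser than the preceding one. The members of $\cQ_j$ are the \emph{cells of level $j$}. They will have the following property:
\begin{equation}\label{eq:cell}
\text{each } Q\in\cQ_j \text{ is connected in } G,\ \text{ and }\ \diam Q\leq Ar_j .
\end{equation}

Let $\cQ_{n+1}$ consist of the singletons. Suppose that $\cQ_{j+1}$ has been constructed, and write $r=r_j$. In this subsection we call the members of $\cQ_{j+1}$ \emph{blocks}. Their diameters are at most $r/10$.

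Choose a maximal subset of $V$ whose points are at mutual distances greater than $r$, and call its points \emph{centres}. For a centre $v$, consider the subgraph induced on the union of the blocks meeting $\cB(v,r/3)$, and let $C_v$ be its component containing $v$. The set $C_v$ is a union of blocks and lies in $B(v,r/2)$. So the sets $C_v$ are disjoint. They are our initial cells.

A closed disc of radius $12r$ contains at most $625$ centres. Hence we can divide the centres into $625$ classes, so that two centres of one class are more than $12r$ apart. We assign the remaining blocks in $625$ rounds, one for each class.

In a given round, for each centre $v$ of the class, let $U_v$ be the union of the blocks which meet $\cB(v,5r)$ and are unassigned at the beginning of the round. These sets are disjoint, since $U_v\subset\cB(v,5.1r)$. For every component $E$ of the subgraph induced on $U_v$ such that $E$ meets $\cB(v,r)$, we proceed as follows.

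$(a)$ If $E$ has a neighbour in a cell, as it stood at the beginning of the round, we add $E$ to one such cell.

$(b)$ Otherwise $E$ becomes a new cell. We call it an \emph{extra cell}, created by $v$.

Every vertex is within distance $r$ of a centre, so it is eventually assigned. The cells stay connected. A cell has diameter at most $21r$ when it is created, and each round increases its diameter by at most $2(10.2r+3\varepsilon)\leq21r$. This gives $\cQ_j$ and proves \eqref{eq:cell}. A cell which is not extra contains exactly one centre.

\subsection{Irregular cells}
A cell of level $j\leq n$ is \emph{round} if it contains a centre $v$ of that level together with all of $V\cap\cB(v,r_j/16)$. The other cells, including the extra ones, are \emph{irregular}. Let $I_j$ be the number of irregular cells of level $j$.

\begin{lemma}\label{lem:irregular}
$\sum_{j=1}^n\psi(r_j)I_j\leq(1+D^3)S$.
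\end{lemma}

\begin{proof}
Write $r=r_j$. For each centre $v$, choose $z\in Z(2r)$ and $z'\in Z(r/8)$ with $|z-v|\leq r/2$ and $|z'-v|\leq r/32$. Both maps $v\mapsto z$ and $v\mapsto z'$ are injective.

Let $E$ be an extra cell at the moment of its creation by $v$, and pick $x_E\in E\cap\cB(v,r)$. We claim that every vertex $y$ in the same component of $K\cap\cB(z,4r)$ as $x_E$ belongs to $E$. By Lemma \ref{lem:chain}, there is a path from $x_E$ to $y$ inside $\cB(v,5r)$. Suppose that it leaves $E$. Its first vertex outside $E$ is not in $U_v$, because $E$ is a component. So this vertex was already assigned, and rule $(a)$ would have applied to $E$. This proves the claim.

Consequently, $v$ and the points $x_E$ lie in distinct components of $K\cap\cB(z,4r)$, and they all belong to $\cB(z,2r)$. Thus $v$ creates at most $\kappa(z,2r)-1$ extra cells.

Next, suppose that $\kappa(z',r/8)=1$. Then $V\cap\cB(v,r/16)$ lies in one component of $K\cap\cB(z',r/4)$. As $r/4+r/32+\varepsilon<r/3$, Lemma \ref{lem:chain} shows that this set is contained in $C_v$. So the cell of $v$ is round. Altogether,
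$$
I_j\leq\sum_{z\in Z(2r)}(\kappa(z,2r)-1)_+\ +\sum_{z'\in Z(r/8)}(\kappa(z',r/8)-1)_+ .
$$
Now use $\psi(r)\leq\psi(2r)$ and $\psi(r)\leq D^3\psi(r/8)$, and sum over $j$.
\end{proof}

\subsection{Weights of the vertices}
For a function $w$ on $V$, we write $w(Q)=\sum_{x\in Q}w(x)$.

\begin{lemma}\label{lem:weight}
There is a function $w:V\to[0,\infty)$ such that $w(Q)\geq\psi(r_j)$ for all $Q\in\cQ_j$, $1\leq j\leq n$, and
$$
w(V)\leq D^5P+(1+D^3)S.
$$
\end{lemma}

\begin{proof}
Start with $w=0$ and treat the levels $j=n,\dots,1$ in turn. Whenever $Q\in\cQ_j$ has $w(Q)<\psi(r_j)$, add the difference to one vertex of $Q$, and mark $Q$ at level $j$.

Consider the marked cells which are not contained in a cell marked later. They are disjoint, and $w(V)$ is the sum of the numbers $\psi(r_j)$ over these cells. By Lemma \ref{lem:irregular}, the irregular ones contribute at most $(1+D^3)S$. If two disjoint round cells have levels $j,j'$ and centres $v,v'$, then $|v-v'|>\max(r_j,r_{j'})/16$. So the discs $B(v,r_j/32)$ are disjoint, and the round cells contribute at most $D^5P$.
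\end{proof}

\section{\textbf{A spanning tree and its branches}}\label{sec:tree}

Choose a spanning tree $T$ of $G$ in which every cell induces a subtree. This is possible by \eqref{eq:cell}: for $j=n,\dots,1$, join the trees of the cells of level $j+1$ inside each cell of level $j$, and finally join the trees of level $1$. Note that a cell meets a path of $T$ in a subpath, or not at all.

\subsection{Exceptional cells}
An edge \emph{leaves} a cell $Q$ if exactly one of its ends lies in $Q$. Let $\deg Q$ be the number of edges of $T$ leaving $Q$. Contracting the cells of level $j$ turns $T$ into a tree, so these edges lead to distinct cells of the same level. Put
$$
\Delta=(6A+1)^2 .
$$
A closed disc of radius $3Ar_j$ contains at most $\Delta$ centres of level $j$. Hence at most $\Delta$ of the edges leaving $Q$ lead to cells which are not extra.

\begin{defi}
A cell $Q$ of level $j\leq n$ is \emph{exceptional} if it is extra or if $\deg Q>2\Delta$. For an edge $e$ of $T$, let $u(e)$ be the sum of $\psi(r_j)$ over all pairs $(j,Q)$ such that $Q\in\cQ_j$ is exceptional and $e$ leaves $Q$.
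\end{defi}

\begin{lemma}\label{lem:edge}
$\sum_{e}u(e)\leq3(\Delta+2)(1+D^3)S$.
\end{lemma}

\begin{proof}
Fix $j$. The extra cells induce a forest in the contracted tree. So the sum of their degrees is at most $(\Delta+2)I_j$. If $\deg Q>2\Delta$, then at least half of the edges leaving $Q$ lead to extra cells. So the sum of the degrees of these cells is at most $2(\Delta+2)I_j$. Now apply Lemma \ref{lem:irregular}.
\end{proof}

\subsection{Branches}
Choose sets $R_1\subset R_2\subset\dots\subset R_{n+1}=V$ such that $R_j$ contains exactly one vertex of each cell of level $j$. Enumerate $V$ as $v_1,v_2,\dots$ so that every $R_j$ is an initial segment. We call $v_1$ the \emph{root}. Let $T_l$ be the smallest subtree containing $v_1,\dots,v_l$.

If $v_l\notin T_{l-1}$, the path from $T_{l-1}$ to $v_l$ is called a \emph{branch}. Its first vertex is its \emph{base}, the vertex $v_l$ is its \emph{tip}, and all its vertices other than the base are its \emph{own vertices}. Every edge of $T$ lies in exactly one branch. Every vertex other than the root is an own vertex of exactly one branch.

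Put $M=2\Delta^2+1$. The next lemma says that a long path which avoids the exceptional cells follows a single branch for a comparable distance.

\begin{lemma}\label{lem:branch}
Let $j\leq n$, and let $\Pi$ be a path of $T$ whose ends are at least $3Ar_j$ apart. Then one of the following holds.

$(i)$ $\Pi$ contains an edge $e$ with $u(e)\geq\psi(r_j)$.

$(ii)$ $\Pi$ contains a subpath of a branch whose ends are at least $r_j/M$ apart.
\end{lemma}

\begin{proof}
All cells in this proof have level $j$. Suppose that $(i)$ fails. The path $\Pi$ meets at least two cells, so each cell that it meets is left by an edge of $\Pi$. Hence none of these cells is exceptional.

Let $T'$ be the smallest subtree containing $R_j$. An edge of $T$ between two cells separates their points of $R_j$, so it belongs to $T'$. Therefore $T'$ contains the part of $\Pi$ which runs from its last vertex in the first cell to its first vertex in the last cell. The ends of this part are at least $Ar_j$ apart. Follow it until it first reaches distance at least $r_j$ from its starting point, and call the resulting path $\Pi'$. The centres of the cells met by $\Pi'$ are within $(A+2)r_j$ of that starting point. So there are at most $\Delta$ such cells.

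Call a vertex of $T'$ \emph{special} if it belongs to $R_j$ or has degree at least $3$ in $T'$. Let $Q$ be a cell met by $\Pi'$. The tree formed by $T'\cap Q$ and the edges leaving $Q$ has at most $\deg Q+1$ leaves, because all leaves of $T'$ are in $R_j$. Thus it has at most $\deg Q-1$ vertices of degree at least $3$. It follows that $Q$ contains at most $\deg Q\leq2\Delta$ special vertices.

The tree $T'$ is a union of branches with tips in $R_j$. A non-special vertex of $T'$ is therefore an interior vertex of one of these branches, and both its edges in $T'$ lie in that branch. So the special vertices cut $\Pi'$ into at most $M$ subpaths, each contained in a branch. One of them satisfies $(ii)$.
\end{proof}

\section{\textbf{Balanced Euler tours}}\label{sec:tour}

\subsection{A colouring lemma}
The colouring in the next proof is the one used by Keszegh \cite{Keszegh} for bottomless rectangles. We need a weighted consequence of it.

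\begin{lemma}\label{lem:colour}
Let $a_1,\dots,a_p\geq0$. The indices can be coloured with two colours so that the following holds. For every interval $I$ of indices and each colour, the sum of the $a_i$ of that colour with $i\in I$ is at least $a^*(I)/4$. Here $a^*(I)$ is the sum of the $a_i$, $i\in I$, with the three largest terms omitted.
\end{lemma}

\begin{proof}
Insert the indices one at a time, in order of decreasing $a_i$, into a list which is kept in the natural order. Some members of the list are coloured, and we maintain two properties:

$(a)$ the colours alternate along the coloured members;

$(b)$ no two consecutive members are both uncoloured.

If the new member has no uncoloured neighbour, leave it uncoloured. Otherwise give it and one such neighbour different colours. They are consecutive, so one of the two ways of doing this preserves $(a)$. Property $(b)$ is preserved in both cases. When all indices have been inserted, colour the remaining ones arbitrarily.

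For $\lambda>0$, the set $\{i:a_i>\lambda\}$ is the list at some stage. Let $N(\lambda)$ be the number of its members in $I$. By $(b)$, at least $(N(\lambda)-1)/2$ of them are coloured at that stage. By $(a)$, at least $(N(\lambda)-3)/4$ of them have each colour. So the sum for each colour is at least
$$
\frac14\int_0^\infty(N(\lambda)-3)_+\,d\lambda=\frac14\,a^*(I).\qedhere
$$
\end{proof}

\subsection{Construction of the tour}
Let $\beta$ be a branch with vertices $x_0,x_1,\dots,x_p$, where $x_0$ is the base. For $i\geq1$, let $H(x_i)$ be the vertex set of the component containing $x_i$ after the edges of $\beta$ are deleted from $T$. Apply Lemma \ref{lem:colour} to
$$
a_i=w(H(x_i)),\qquad 1\leq i\leq p,
$$
and name the two colours \emph{outward} and \emph{return}.

We define two kinds of timed closed walks by a joint recursion. Traversing an edge $e$ always takes time $u(e)$, which may be zero.

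$(1)$ The \emph{stop} at a vertex $x$ consists in waiting at $x$ for time $w(x)$, and then making the tours of all branches with base $x$, in any order.

$(2)$ The \emph{tour} of $\beta$ goes along $\beta$ from $x_0$ to $x_p$ and back. For each $i\geq1$ it makes the stop at $x_i$ once, on the outward or on the return journey according to the colour of $i$. (At the tip the two choices coincide.)

The recursion is well founded, since a branch based at an own vertex of $\beta$ is created after $\beta$. By induction, the stop at $x_i$ includes the waiting at every vertex of $H(x_i)$, so it lasts at least $a_i$.

Let $\omega$ be the stop at the root. It traverses each edge of $T$ once in each direction, so it is an Euler tour of the doubled tree. Its duration is $w(V)+2\sum_eu(e)$. By Lemmas \ref{lem:weight} and \ref{lem:edge}, this is at most a number $\Theta<\infty$ which does not depend on $n$.

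\subsection{The time needed to move}
Fix an integer $s$ with $L^s\geq6(A+1)M$.

\begin{lemma}\label{lem:time}
Let $1\leq j\leq n-s$. If a subwalk of $\omega$ goes from $x$ to $y$ and $|x-y|\geq3Ar_j$, then it lasts at least $\psi(r_{j+s})/4$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the path of $T$ from $x$ to $y$. The subwalk traverses every edge of $\Pi$ in the direction from $x$ to $y$. In case $(i)$ of Lemma \ref{lem:branch}, there is nothing more to prove. So let $J\subset\Pi$ be a subpath of a branch $\beta$, with ends at least $r_j/M$ apart.

If $J$ meets $k$ cells of level $j+s$, then its ends are at most $k(A+1)r_{j+s}$ apart. Hence $k\geq6$, and at least four of these cells contain neither end of $J$. Let $Q$ be such a cell. Since $Q\cap\beta$ is a subpath, it consists of interior vertices of $J$. Since $Q$ is a subtree, it is contained in the union of the sets $H(x_i)$ with $x_i\in Q\cap\beta$. Thus
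$$
\sum_{x_i\in Q\cap\beta}a_i\geq w(Q)\geq\psi(r_{j+s}).
$$
Let $I$ be the interval of indices of the interior vertices of $J$. Omitting three terms leaves one of the four cells untouched. Therefore $a^*(I)\geq\psi(r_{j+s})$.

The subwalk traverses the first and the last edge of $J$ in the same direction along $\beta$. These two traversals belong to the same journey of the tour of $\beta$, outward or return. So the subwalk contains all the stops of that journey at interior vertices of $J$. By Lemma \ref{lem:colour}, they last at least $a^*(I)/4$ in total.
\end{proof}

\section{\textbf{Proof of Theorem \ref{thm:tour}}}\label{sec:limit}

Let $n>s$. Write $\omega$ as a sequence of vertices $y_0,\dots,y_m$, reached at times $0=t_0\leq\dots\leq t_m\leq\Theta$, where each step is either a wait or the traversal of an edge. Put $\delta_n=3Ar_{n-s}$. We claim that there is a constant $C$, independent of $n$, such that
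\begin{equation}\label{eq:discrete}
\psi(|y_a-y_b|)\leq C|t_a-t_b|\quad\text{whenever }|y_a-y_b|\geq\delta_n .
\end{equation}
Indeed, let $j\geq1$ be the least integer with $3Ar_j\leq|y_a-y_b|$. Then $j\leq n-s$ and
$$
|y_a-y_b|\leq L\max(3A,\diam K)\,r_j .
$$
So \eqref{eq:discrete} follows from Lemma \ref{lem:time} and the doubling property of $\psi$.

Define $\gamma_n:[0,\Theta]\to K$ by $\gamma_n(t)=y_a$, where $a$ is the largest index with $t_a\leq t$. Let $t<t'$ have indices $a<b$. Then $0\leq t_b-t_{a+1}\leq t'-t$ and $|y_a-y_{a+1}|\leq3\varepsilon\leq\delta_n$. Hence, for all $t,t'$,
\begin{equation}\label{eq:equi}
|\gamma_n(t)-\gamma_n(t')|\leq\psi^{-1}(C|t-t'|)+2\delta_n .
\end{equation}
By \eqref{eq:discrete}, each $y_a$ is within $\delta_n$ of $\gamma_n(t_a)$. The tour visits all of $V$, so every point of $K$ is within $2\delta_n$ of the image of $\gamma_n$.

Choose a subsequence of $(\gamma_n)$ which converges on a countable dense subset of $[0,\Theta]$. As $\delta_n\to0$, inequality \eqref{eq:equi} shows that it converges uniformly to a map $\gamma:[0,\Theta]\to K$ with
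$$
\psi(|\gamma(t)-\gamma(t')|)\leq C|t-t'|.
$$
The image of $\gamma$ is compact and dense in $K$, so it equals $K$. A linear change of time completes the proof. \hfill$\Box$

\section{\textbf{Estimates for the Brownian trace}}\label{sec:BM}

Let $W$ be a planar Brownian motion started at $0$, and let $\zeta$ be an independent exponential time with mean $1$. In this section
$$
K=W[0,\zeta].
$$
We denote by $K^r$ the closed $r$-neighbourhood of $K$, and by $|K^r|$ its area. The letter $C$ denotes absolute constants, and $\ell(r)=1+\log(1/r)$ for $0<r\leq1$.

\subsection{Hitting a disc}
Let $g(\rho)=\mathsf K_0(\sqrt2\rho)$, where $\mathsf K_0$ is the modified Bessel function of the second kind. The function $g(|x|)$ is the radial solution of $\frac12\nabla^2 f=f$ which vanishes at infinity. This gives the classical formula
\begin{equation}\label{eq:hit}
\P_x\bigl(W\text{ hits }\cB(z,r)\text{ before }\zeta\bigr)=\frac{g(|x-z|)}{g(r)},\qquad |x-z|\geq r.
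\end{equation}
The function $g$ is positive, decreases exponentially at infinity, and satisfies $g(\rho)=\log(1/\rho)+O(1)$ as $\rho\to0$. Integrating \eqref{eq:hit} over $z$, we get the usual bound for the Wiener sausage:
\begin{equation}\label{eq:sausage}
\E|K^{2r}|\leq\frac{C}{\ell(r)},\qquad 0<r\leq1 .
\end{equation}

\subsection{Splitting numbers}

\begin{lemma}\label{lem:split}
For $0<r\leq1$,
$$
\E\sum_{z\in Z(r)}(\kappa(z,r)-1)_+\leq\frac{C}{r^2\ell(r)^2}.
$$
\end{lemma}

\begin{proof}
Fix $z$. Put $\tau_0=0$, and for $l\geq1$ define
$$
\sigma_l=\inf\{t\geq\tau_{l-1}:|W(t)-z|\leq r\},\qquad
\tau_l=\inf\{t\geq\sigma_l:|W(t)-z|=2r\}.
$$
These times are finite almost surely. We call $W[\sigma_l,\tau_l]$ the $l$-th \emph{crossing}. Let $N$ be the number of $l$ with $\sigma_l\leq\zeta$. The set $K\cap\cB(z,r)$ is covered by the $N$ sets $W[\sigma_l,\tau_l\wedge\zeta]$, which are connected subsets of $K\cap\cB(z,2r)$. Hence $\kappa(z,r)\leq N$.

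Say that a crossing \emph{surrounds} if it contains a closed curve in the annulus $\{r<|x-z|<2r\}$ with non-zero winding number about $z$. Each crossing passes through the circle of radius $3r/2$. By the strong Markov property and the invariance under scaling and rotation, there is an absolute constant $p>0$ such that each crossing surrounds with conditional probability at least $p$, given $\zeta$ and the path before it.

Let $F$ be the event that $N\geq1$ and none of the first $N-1$ crossings surrounds. If one of them does surround, then it meets every other crossing. In that case $\kappa(z,r)\leq2$, and equality requires $\zeta<\tau_N$. Therefore
\begin{equation}\label{eq:kappa}
(\kappa(z,r)-1)_+\leq N\mathbf 1_F+\mathbf 1_{\{|W(\zeta)-z|\leq2r\}} .
\end{equation}

Let $q$ be the supremum of $\P_x(\zeta<\sigma_2)$ over $x\in\cB(z,r)$. For such $x$ we have $\P_x(\zeta\leq\tau_1)\leq\E_x\tau_1\leq2r^2$. So \eqref{eq:hit} gives
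$$
q\leq2r^2+1-\frac{g(2r)}{g(r)}\leq\frac{C}{\ell(r)} .
$$
By the strong Markov property at $\sigma_l$ and the lack of memory of $\zeta$,
\begin{align*}
\P(F,\ N=l)&\leq q\,\P(\sigma_l\leq\zeta,\text{ none of the first $l-1$ crossings surrounds})\\
&\leq q\,(1-p)^{l-1}\,\P(\sigma_1\leq\zeta).
\end{align*}
Multiplying by $l$ and summing, we obtain
$$
\E[N\mathbf 1_F]\leq\frac{C}{\ell(r)}\,\P(z\in K^r).
$$

The discs $B(z,r/8)$ with $z\in Z(r)\cap K^r$ are disjoint and contained in $K^{2r}$. By \eqref{eq:sausage}, their expected number is at most $C/(r^2\ell(r))$. Finally, the last term of \eqref{eq:kappa} is non-zero for at most $C$ points of $Z(r)$, and $r^2\ell(r)^2\leq1$. The lemma follows.
\end{proof}

\subsection{Convergence of the two sums}

\begin{lemma}\label{lem:finite}
Let $h$ satisfy \eqref{eq:h} and $\int_1^\infty h(x)x^{-2}dx<\infty$. Then $P_{\psi_h}(K)$ and $S_{\psi_h}(K)$ are almost surely finite.
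\end{lemma}

\begin{proof}
By Lemma \ref{lem:split},
$$
\E\, S_{\psi_h}(K)\leq C\sum_{i\geq0}\frac{h(i\log2)}{(1+i)^2}<\infty .
$$

Consider a family of disjoint discs centred in $K$, and put $\rho_l=\exp(-2^l)$. The discs with radii in $(\rho_{l+1},\rho_l]$ have total area at most $|K^{\rho_l}|$. Those with radii in $(\rho_0,1]$ have total area at most $|K^1|$. Hence
$$
\pi P_{\psi_h}(K)\leq h(1)|K^1|+\sum_{l\geq0}h(2^{l+1})\,|K^{\rho_l}| .
$$
By \eqref{eq:sausage}, the expectation of the right-hand side is at most $C\sum_{l\geq0}2^{-l}h(2^l)$. This series converges together with the integral.
\end{proof}

\section{\textbf{Proof of Theorem \ref{thm:main}}}\label{sec:main}

\subsection{The convergent case}
By Lemma \ref{lem:finite} and Fubini's theorem, there is a deterministic $t>0$ such that the packing content and the splitting sum of $W[0,t]$ are almost surely finite. By Theorem \ref{thm:tour}, this set almost surely admits a $\psi_h$-parametrization. Since $\psi_h$ is doubling, a dilation of a $\psi_h$-curve is a $\psi_h$-curve. Brownian scaling now gives $(i)$.

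\subsection{Lower density of the occupation measure}
We use two classical facts.

\emph{Ray's representation} \cite{Ray}. Let $X$ be a planar Brownian motion started at $0$. Consider the time that it spends in $\cB(0,e^{-x})$ before leaving the unit disc. As a process in $x\geq0$, this has the law of $\int_x^\infty e^{-2y}|Y(y)|^2dy$, where $Y$ is a planar Brownian motion started at $0$. (This is the first Ray--Knight theorem \cite[Chapter XI]{RY}, applied to $\log|X|$ in its intrinsic time.)

\emph{The Dvoretzky--Erd\H os test} (\cite{DE}; see \cite[Theorem 3.22]{MP}). Let $Y$ be a Brownian motion in $\R^4$, and let $h$ satisfy \eqref{eq:h}. If $\int_1^\infty h(x)x^{-2}dx=\infty$, then $\liminf_{x\to\infty}|Y(x)|^2/h(x)=0$ almost surely.

\begin{lemma}[cf.\ \cite{LT}]\label{lem:density}
If $\int_1^\infty h(x)x^{-2}dx=\infty$, then almost surely
\begin{equation}\label{eq:density}
\liminf_{r\to0}\frac{\mu(\cB(x,r))}{\psi_h(r)}=0\quad\text{for $\mu$-almost every }x .
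\end{equation}
\end{lemma}

\begin{proof}
By Fubini's theorem, it suffices to consider $x=W(t)$ for a fixed $t\in(0,1)$. Extend $W(t+\cdot)-W(t)$ and $W(t-\cdot)-W(t)$ to two independent Brownian motions. Let $O_R(r)$ be the sum of the times that they spend in $\cB(0,r)$ before leaving $B(0,R)$. For all large integers $R$ we have $\mu(\cB(W(t),r))\leq O_R(r)$ for every $r$. By scaling and the doubling property, it is enough to show that $\liminf_{r\to0}O_1(r)/\psi_h(r)=0$ almost surely. By Ray's representation, this amounts to
\begin{equation}\label{eq:Y}
\liminf_{x\to\infty}\frac1{h(x)}\int_0^\infty e^{-2y}|Y(x+y)|^2\,dy=0,
\end{equation}
where $Y$ is a Brownian motion in $\R^4$.

By the Dvoretzky--Erd\H os test, the stopping times
$$
x_l=\inf\{x\geq l:|Y(x)|^2\leq h(x)/l\},\qquad l\geq1,
$$
are almost surely finite. Put $\xi_l=\int_0^\infty e^{-2y}|Y(x_l+y)-Y(x_l)|^2dy$. Then $\E\xi_l=1$, so $\liminf\xi_l<\infty$ by Fatou's lemma. At $x=x_l$, the expression in \eqref{eq:Y} is at most $1/l+2\xi_l/h(l)$. The divergence of the integral forces $h(l)\to\infty$, and \eqref{eq:Y} follows.
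\end{proof}

\subsection{The divergent case}
Assume that \eqref{eq:density} holds. Let $\gamma$ be any $\psi_h$-curve, with constant $C$ and image $\Gamma$. By \eqref{eq:density}, $\mu$ has no atoms, so we may assume that $\diam\Gamma>0$.

Fix $\eta>0$. By the Vitali covering theorem for Radon measures \cite[Theorem 2.8]{Mattila}, $\mu$-almost all of $\Gamma$ is covered by disjoint discs $\cB(x_i,\rho_i)$ such that
$$
x_i\in\Gamma,\qquad\rho_i<\tfrac12\diam\Gamma,\qquad\mu(\cB(x_i,\rho_i))\leq\eta\,\psi_h(\rho_i).
$$
The curve passes through $x_i$ and is not contained in $\cB(x_i,\rho_i)$. So there is a time interval during which it stays in this disc and joins the centre to the boundary, in one direction or the other. The length of this interval is at least $\psi_h(\rho_i)/C$. These intervals are disjoint, whence $\sum_i\psi_h(\rho_i)\leq C$ and $\mu(\Gamma)\leq\eta C$. Letting $\eta\to0$, we get $\mu(\Gamma)=0$. This proves $(ii)$. \hfill$\Box$

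\end{document}
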